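\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\dd}{\mathrm d}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\Airy}{\mathrm{Airy}_\beta}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{All Gibbs measures of the one-dimensional log-gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
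We find all solutions of the Dobrushin--Lanford--Ruelle (DLR) equations of the one-dimensional log-gas, for every $\beta>0$, with no assumption of stationarity, finite energy, density or moments. The equations that Dereudre, Hardy, Lebl\'e and Ma\"ida established for $\Sine$ are solved exactly by the mixtures of its dilations. If a force coming from infinity is allowed, the extremal Gibbs measures are the affine images of $\Sine$, of $\Airy$ and of the Gaussian $\beta$-ensembles, together with the vacuum. In particular, $\Airy$ satisfies DLR equations, which determine it up to a random translation, and it is tail trivial. We also show that the bulk and edge loop equations imply the DLR equations. This proves the conjecture of Bourgade and Huang that loop equations characterize $\Sine$ and $\Airy$ for all $\beta>0$.
\end{abstract}

\section{Introduction and main results}

\subsection{The log-gas and its microscopic limits}

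Fix $\beta>0$. The Gaussian $\beta$-ensemble is the log-gas on $\R^N$ with density proportional to
\begin{equation}\label{GbE}
\prod_{j<k}|\lambda_j-\lambda_k|^\beta\prod_{j}e^{-\beta\lambda_j^2/4}.
\end{equation}
It has two microscopic limits as $N\to\infty$.

\paragraph{The bulk.} Inside the spectrum one obtains the stationary process $\Sine$ \cite{VV,KS}, which we normalize to have intensity one.

\paragraph{The edge.} By \cite[Theorem 1.1]{RRV}, for each $k$ the $k$ largest of the numbers $N^{1/6}(\lambda_j-2\sqrt N)$ converge jointly in law. The limits form a sequence decreasing to $-\infty$, called the $\Airy$ process.

\subsection{Infinite Gibbs measures}

\subsubsection{Context for the DLR formalism}

An infinite system is described by its conditional laws in bounded windows. The main theorem of Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM} identifies these laws for $\Sine$: they are finite log-gases in the potential of the exterior particles. The converse problem is to find all processes with these conditional laws. It has recently been solved within classes of processes whose large-scale behavior is prescribed in advance \cite{As,CL}. We solve it with no restriction, by showing that the equations themselves dictate the large-scale behavior.

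\subsubsection{Terminology and notation}

A \emph{configuration} $\g$ is a locally finite integer-valued measure on $\R$, and $\g_\La$ is its restriction to $\La$. Sums and products over $\g$ count multiplicities. Throughout, $\La=(-R,R)$ with $R>0$, and $N=\g(\La)$ when a window is in use. A weight $\omega$ on $\La$ defines the probability density
\begin{equation}\label{rho}
\varrho(x_1,\dots,x_N)\propto\prod_{j<k}|x_j-x_k|^\beta\prod_j\omega(x_j)\qquad\text{on }\La^N.
\end{equation}
We consider two weights, the first being that of \cite{DHLM}:
\begin{equation}\label{weights}
\omega^{\rm bulk}(x)=\lim_{L\to\infty}\prod_{\substack{u\in\g_{\La^c}\\|u|\le L}}\Big|1-\frac xu\Big|^\beta,\qquad
\omega^{\rm edge}(x)=\lim_{L\to\infty}e^{-2\beta x\sqrt L/\pi}\prod_{\substack{u\in\g_{\La^c}\\|u|\le L}}\Big|1-\frac xu\Big|^\beta .
\end{equation}
A probability measure on configurations \emph{solves the bulk} (or \emph{edge}) \emph{DLR equations} if the following holds for every $\La$. Almost surely the corresponding limit exists in $(0,\infty)$ for all $x\in\La$, and given $\g_{\La^c}$ and $N$ the points in $\La$ have density \eqref{rho}.

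Both cases fit into a framework in which no summation rule has to be chosen. Let $\HH$ be the set of functions
\[
s(z)=b+cz+\int\Big(\frac1{u-z}-\frac u{1+u^2}\Big)\g(\dd u),\qquad z\in\C\setminus\R,
\]
where $b\in\R$, $c\ge0$ and $\g$ is a configuration with $\int(1+u^2)^{-1}\dd\g<\infty$. These are the particle-generated Nevanlinna functions of \cite{HZ,BH}. One should read $-s$ as a force field, with $b$ and $c$ accounting for charges at infinity. We give $\HH$ the topology of locally uniform convergence. By the classical theory of Nevanlinna functions, $\HH$ is Polish, the sets $\{|s(i)|\le K\}$ are compact, and $s\mapsto\g$ is continuous for the vague topology.

Put $s_{\La^c}(z)=s(z)-\sum_{u\in\g_\La}(u-z)^{-1}$ and $\FF_\La=\sigma(s_{\La^c},N)$. Let $V$ be a primitive of $s_{\La^c}$ on $\La$. The \emph{Gibbs kernel} $G_\La$ draws $x_1,\dots,x_N$ from \eqref{rho} with $\omega=e^{-\beta V}$, and returns $s_{\La^c}+\sum_j(x_j-z)^{-1}$.

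\begin{definition}
A \emph{Gibbs measure} is a probability measure $P$ on $\HH$ with $PG_\La=P$ for all $\La$.
\end{definition}

The kernels are consistent, so it suffices to check this along a sequence $R\to\infty$, and the analogous identity then holds in every bounded window. In particular, \emph{affine maps} preserve the set of Gibbs measures. By this we mean the maps $s\mapsto\lambda^{-1}s((\cdot-e)/\lambda)$ with $\lambda\ne0$ and $e\in\R$, which send each particle $u$ to $e+\lambda u$.

\subsubsection{Statement of the results}

Our first theorem is the full converse of the DLR equations of \cite{DHLM}, together with its counterpart at the edge.

\begin{theorem}\label{thm:DLR}
Let $\beta>0$.
\begin{description}
\item[(A) Bulk.] The solutions of the bulk DLR equations are exactly the mixtures of the dilations of $\Sine$ of intensity $\rho\in[0,\infty)$, where $\rho=0$ stands for the empty configuration. In particular every solution is stationary, and $\Sine$ is the only one for which $\g([0,L])/L\to1$ in probability.
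\item[(B) Edge.] The solutions of the edge DLR equations are exactly the mixtures of the translates of $\Airy$. Moreover, $\Airy$ has a trivial tail $\sigma$-algebra.
\end{description}
\end{theorem}

It follows from a classification of all Gibbs measures. Consider the two formulas
\begin{equation}\label{fields}
s(z)=\lim_{L\to\infty}\sum_{u\in\g,\,|u|\le L}\frac1{u-z},\qquad
s(z)=\lim_{L\to\infty}\Big(\frac{2\sqrt L}\pi+\sum_{u\in\g,\,|u|\le L}\frac1{u-z}\Big).
\end{equation}
Let $\mathsf S$ be the law of the first under $\Sine$, and $\mathsf A$ the law of the second under $\Airy$. The existence of these limits is part of the next statement. For an integer $N\ge0$, $c>0$ and $h\in\R$, or for $N=c=0$ and $h\in\R$, let $\mathsf H_{N,c,h}$ be the law of $cz+h+\sum_{j\le N}(x_j-z)^{-1}$, where $(x_j)$ has density proportional to
\begin{equation}\label{hermite}
\prod_{j<k}|x_j-x_k|^\beta\prod_je^{-\beta(cx_j^2/2+hx_j)}.
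\end{equation}

\begin{theorem}[Classification]\label{thm:class}
For every $\beta>0$, the extremal Gibbs measures are the dilations of $\mathsf S$, the affine images of $\mathsf A$, and the measures $\mathsf H_{N,c,h}$. Every Gibbs measure is a mixture of these in exactly one way.
\end{theorem}

The last result concerns the loop equations. Set
\[
\kappa=\frac2\beta-1,\qquad Y(z)=s(z)^2+\kappa s'(z).
\]

\begin{theorem}[Loop equations]\label{thm:loop}
Let $\beta>0$, and let $p(z)=-1$ or $p(z)=z$. Let $P$ be a law on $\HH$ under which $s(i)$ has moments of all orders. Suppose that for all $k\ge0$ and $z,w_1,\dots,w_k\in\C\setminus\R$,
\begin{equation}\label{hier}
\E\Big[(Y(z)-p(z))\prod_{j=1}^ks(w_j)\Big]+\frac2\beta\sum_{j=1}^k\E\Big[\partial_{w_j}\frac{s(z)-s(w_j)}{z-w_j}\prod_{l\ne j}s(w_l)\Big]=0,
\end{equation}
the quotient being extended by continuity to $w_j=z$. If $p=-1$, then $P$ is the dilation of $\mathsf S$ of intensity $1/\pi$. If $p=z$, then $P=\mathsf A$.
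\end{theorem}

\paragraph{Relation to previous results:} The uniqueness question was raised in \cite[Section 1.3]{DHLM}. For $\beta=2$ it follows from the work of Kuijlaars and Mi\~na-D\'iaz \cite{KM}. For general $\beta$, Assiotis \cite{As} proved that $\Sine$ is the only stationary solution of finite renormalized energy, and observed that uniqueness fails without the energy condition. Chabredier and Lebl\'e \cite{CL} proved uniqueness without stationarity, assuming that $\E(\g(I)-|I|)^2\le C\log^2(2+|I|)$ for all intervals with $|I|\ge1$. Either hypothesis forces unit density. Theorem~\ref{thm:DLR}(A) removes both, and shows that dilation is the only source of non-uniqueness. Tail triviality of $\Sine$ is due to Assiotis and Suzuki \cite{AS}.

\paragraph{The edge:} For $\beta=2$, conditional measures of determinantal processes were computed by Bufetov \cite{Bu}. The counterterm in \eqref{fields} appears in the work of Osada and Tanemura \cite{OT} on $\beta=1,2,4$. To our knowledge, Theorem~\ref{thm:DLR}(B) is new for general $\beta$. Since $\Airy$ is number-rigid \cite{GGLL}, the conditioning on $N$ can be dropped for it, just as for $\Sine$ in \cite{DHLM}.

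\paragraph{Loop equations:} Bourgade and Huang \cite{BH} proved that \eqref{hier} characterizes $\Sine$ and $\Airy$ when $\beta$ is rational. Theorem~\ref{thm:loop} settles their Conjecture 1.13, which is the same statement for all $\beta>0$. The problem of relating their hierarchy to the DLR equations was raised in \cite{As}.

\subsection{Related questions and perspectives}

Our results concern Gibbs measures and give no rate of convergence. For $\beta=2$, \cite{KM} proves that the Gibbs kernels converge for every sufficiently regular \emph{deterministic} boundary condition; we do not prove this for other $\beta$. It would also be natural to add a wall or a fixed charge, which should bring the hard-edge and Hua--Pickrell processes into the list.

\subsection{Strategy for the proof and plan of the paper}

In Section~\ref{sec:loop} we integrate by parts in the Gibbs kernels and apply Liouville's theorem. This attaches to any Gibbs measure a random real polynomial $p$ of degree at most two, with $s^2\approx p$ far from the real axis. It is this step that dispenses with a priori assumptions. The moment argument of Bourgade, Mody and Pain \cite{BMP}, used in infinite volume in \cite{BH}, then locates the particles. Up to affine maps, only $p=-\pi^2$ and $p=z$ allow infinitely many of them.

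In Section~\ref{sec:unique} we prove uniqueness for these two polynomials. In the bulk we first obtain stationarity by an infinitesimal form of the argument of \cite{FP}, which is also used in \cite{AS,CL}. We then exploit convexity in the gaps, an idea of \cite{EHL}, and an $e^{o(n)}$ comparison with a reference gas, as in \cite{As}. Here the Pr\'ekopa--Leindler inequality, applied in the manner of \cite{Ma}, replaces entropy and transport. At the edge we use a monotone comparison with a small translate, in the spirit of \cite{AH,HZ}. Section~\ref{sec:converse} derives the DLR equations from \eqref{hier}. The uniqueness theorems of \cite{As,CL,EHL,BH} are not used.

\section{From DLR equations to discrepancy estimates}\label{sec:loop}

\subsection{Test functions and invariant variables}

For $s\in\HH$ and $y=|\Im z|>0$, the integral representation gives
\begin{equation}\label{basic}
|s(z)|\le C|s(i)|\frac{1+|z|^2}{y},\qquad |s'(z)|\le c+\int\frac{\g(\dd u)}{|u-z|^2}=\frac{|\Im s(z)|}y.
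\end{equation}
After an affine change of variable, the first bound also gives $|s(i)|\le C_w|s(w)|$ for $w\notin\R$. We write
\[
z_n=i2^n,\qquad\tau_n=\int\frac{\g(\dd u)}{u^2+4^n},\qquad\text{so that}\quad 2^n\tau_n=\Im\big(s(z_n)-cz_n\big).
\]

A \emph{test function} is a smooth function $F$ of $s(w_0)$ and of finitely many further variables $s^{(l)}(w)$, which vanishes when $s(w_0)$ lies outside some compact set. It has compact support in $\HH$. For bounded $\psi:\R\to\C$, let $\nabla_\psi F=\sum_j\psi(x_j)\partial_{x_j}F$, the sum running over the particles. Explicitly, $\nabla_\psi$ is defined by the chain rule from $\overline{s(w)}=s(\bar w)$ and
\[
\nabla_\psi s(w)=-\int\frac{\psi(u)}{(u-w)^2}\g(\dd u).
\]
For a test function, $|\nabla_\psi F|\le C_F\|\psi\|_\infty$. We put $r_z(u)=(u-z)^{-1}$ and $\nabla_z=\nabla_{r_z}$. Note that $\nabla_zs(w)=-\partial_w\frac{s(z)-s(w)}{z-w}$.

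A Borel function on $\HH$ is \emph{invariant} if it is unchanged when finitely many particles are moved, a move from $x$ to $x'$ adding $(x'-z)^{-1}-(x-z)^{-1}$ to $s$. The kernels $G_\La$ preserve such a function. Hence the conditional laws of a Gibbs measure given an invariant variable are almost surely Gibbs measures. Under a Gibbs measure, $\g$ is almost surely simple and avoids any given point.

\subsection{The polynomial of a Gibbs measure}

\begin{lemma}\label{lem:poly}
If $P$ is a Gibbs measure and $F$ a test function, then $\Phi_F(z)=\E[Y(z)F-\frac2\beta\nabla_zF]$ is a polynomial of degree at most two.
\end{lemma}

We postpone the proof to Section~\ref{sec:aux}. For $s\in\HH$, let $p_s$ be the polynomial of degree at most two such that $Y(z_n)-p_s(z_n)\to0$, when there is one. Moving finitely many particles changes $s(z_n)=O(2^n)$ and $s'(z_n)$ by $O(4^{-n})$, so $p_s$ is invariant. Since $s(z_n)/z_n\to c$ and $s'(z_n)$ is bounded, the coefficient of $z^2$ in $p_s$ is $c^2$.

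\begin{proposition}\label{prop:p}
Under any Gibbs measure, $p_s$ almost surely exists and has real coefficients. With $p=p_s$, every test function satisfies
\begin{equation}\label{loop}
\E\big[(Y(z)-p(z))F\big]=\frac2\beta\,\E[\nabla_zF],\qquad z\in\C\setminus\R.
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth compactly supported function of $s(i)$ with values in $[0,1]$. Constants may depend on $\chi$. Let $T$ be the shift $n\mapsto n+1$ and set
\[
Z_n=(T-1)(T-2)(T-4)Y(z_n),\qquad\psi_n=(T-1)(T-2)(T-4)r_{z_n}.
\]
The operator annihilates $1$, $z_n$ and $z_n^2$. So Lemma~\ref{lem:poly} gives $\E[Z_nF]=\frac2\beta\E[\nabla_{\psi_n}F]$.

We have $|\psi_n|\le C2^{-n}$. On the support of $\chi$, for $n\le k\le n+3$,
\[
|s(z_k)|\le C2^n,\qquad|\nabla_{\psi_n}s(\bar z_k)|+|\nabla_{\psi_n}s'(\bar z_k)|\le C2^{-n}\tau_n,\qquad\tau_n\le C.
\]
Thus $|\nabla_{\psi_n}\bar Z_n|\le C\tau_n$ there, while $|\nabla_{\psi_n}\chi|\le C2^{-n}$. The choice $F=\chi^2\bar Z_n$ gives $\|\chi Z_n\|_2^2\le C2^{-n}\|\chi Z_n\|_2+C\E[\chi^2\tau_n]$, hence
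\begin{equation}\label{boot}
\|\chi Z_n\|_2^2\le C4^{-n}+C\,\E[\chi^2\tau_n].
\end{equation}

We use this twice. First, the right side is bounded. Solving the recurrence in $L^2$, one factor at a time, gives $\chi Y(z_n)=B4^n+O(2^n)$ for some $B\in L^2$. The pointwise limit identifies $B=-\chi c^2$. Since $\chi s'(z_n)$ is bounded, we get
\[
\|\chi(s(z_n)^2-c^2z_n^2)\|_2\le C2^n.
\]
Because $\Im s(z_n)\ge0$, we have $2^n\tau_n\le|s(z_n)-cz_n|\le|s(z_n)+cz_n|$. Therefore $\E[\chi\tau_n^2]\le C2^{-n}$.

Now \eqref{boot} improves to $\|\chi Z_n\|_2\le C2^{-n/4}$. For $\lambda\ge1$, the equation $(T-\lambda)f_n=g_n$ has the solution $f_n=-\sum_{k\ge0}\lambda^{-k-1}g_{n+k}$, which inherits this decay. So $\chi Y(z_n)$ is a combination of $1,z_n,z_n^2$ with coefficients in $L^2$, plus an error of norm $O(2^{-n/4})$. The error tends to zero almost surely. As $\chi$ is arbitrary, $p_s$ exists almost surely.

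Given $F$, take $\chi=1$ on its support. The polynomial $\Phi_F(z)-\E[p_s(z)F]$ tends to zero along $z_n$, so it vanishes. This is \eqref{loop}. For real $F$ we have $\Phi_F(\bar z)=\overline{\Phi_F(z)}$. The imaginary parts of the coefficients of $p_s$ are therefore orthogonal to all real test functions, and so they vanish.
\end{proof}

A Gibbs measure is \emph{of type $p$} if $p_s$ is almost surely equal to the deterministic polynomial $p$. By Proposition~\ref{prop:p}, this is equivalent to \eqref{loop} for that $p$. It follows that an affine map changes the type to $\lambda^{-2}p((z-e)/\lambda)$. Conditioning on $p_s$ writes any Gibbs measure as a mixture of Gibbs measures of fixed type.

\subsection{The local law}

The following is the argument of \cite{BMP}, with a cutoff that removes the need for moments.

\begin{proposition}\label{prop:local}
Let $p$ be a deterministic real polynomial, and let $P$ satisfy \eqref{loop} for all test functions. Let $y=\Im z>0$ and $Q=s(z)^2-p(z)$. For every integer $q\ge1$, with $C$ depending only on $\beta$,
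\begin{align}
\|Q\|_{2q}&\le C\Big(\frac{\sqrt{q|p(z)|}}y+\frac q{y^2}\Big),\label{local1}\\
\|Q\|_{2q}^2&\le\frac{Cq}{y^2}\,\big\||s(z)|\Im s(z)\big\|_q.\label{local2}
\end{align}
The same bounds hold under the assumptions of Theorem~\ref{thm:loop}.
\end{proposition}

\begin{proof}
Put $M=(|s(z)|\Im s(z))^{1/2}/y$. By \eqref{basic}, $|s'(z)|\le M$ and $|\nabla_zQ|,|\nabla_z\bar Q|\le2M^2$. Let $\theta=\theta_0(|Q|^2/K)$, where $\theta_0\in C_c^\infty(\R;[0,1])$ equals one near zero. The test function $F=Q^{q-1}\bar Q^q\theta^{2q}$ satisfies
\[
|\nabla_zF|\le Cq|Q|^{2q-2}\theta^{2q-1}M^2,
\]
uniformly in $K$. The variables $U=\theta|Q|$ and $M_\theta=\theta^{1/2}M$ are bounded, and \eqref{loop} gives
\[
\E U^{2q}\le C\,\E\big[U^{2q-1}M_\theta+qU^{2q-2}M_\theta^2\big].
\]
By H\"older's inequality, $\|U\|_{2q}\le C\sqrt q\,\|M_\theta\|_{2q}$. Moreover $y^2M_\theta^2\le|p(z)|+U$. These give both bounds with $U$ in place of $Q$, and we let $K\to\infty$. Finally, \eqref{hier} is \eqref{loop} for monomials in the variables $s(w)$, so in that setting the same proof works with $\theta=1$.
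\end{proof}

If $\deg p\le1$, then \eqref{local1} at the points $z_n$, \eqref{basic} and the Borel--Cantelli lemma imply that $p_s=p$ almost surely.

\subsection{The three regimes}

We will use an elementary inequality. For complex numbers $s,\ell$ with $\Im\ell\ge0$,
\begin{equation}\label{elem}
\Im s-\Im\ell\le\min_\pm|s\pm\ell|\le\min\Big(\frac{|s^2-\ell^2|}{|\ell|},\,|s^2-\ell^2|^{1/2}\Big).
\end{equation}

\begin{lemma}[Finite systems]\label{lem:finite}
A Gibbs measure of type $p$, where $p$ has degree two or is a nonnegative constant, is a mixture of the measures $\mathsf H_{N,c,h}$.
\end{lemma}

\begin{proof}
Write $p=(cz+h_0)^2+d$ with $h_0,d$ real, and $d=0$ if $c=0$. Apply \eqref{elem} to $s(z_n)$ and $\ell=cz_n+h_0$. By \eqref{local1}, $\|s(z_n)^2-\ell^2\|_2$ is $O(1)$ if $c>0$, is $O(2^{-n})$ if $c=0\ne h_0$, and is $O(4^{-n})$ if $c=h_0=0$. In each case $\E[2^n\tau_n]=O(2^{-n})$. Since $4^n\tau_n\uparrow\g(\R)$, the configuration is almost surely finite.

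Thus $s=cz+h+\sum_{j\le N}(x_j-z)^{-1}$ with $N=\g(\R)$, and $(N,c,h)$ is invariant. Condition on this triple. By the Gibbs property, the law of the particles is proportional to \eqref{hermite} on every $\La^N$, hence on $\R^N$. So \eqref{hermite} is integrable. This excludes $c=0$ with $N\ge1$, as one sees by integrating over the center of mass.
\end{proof}

The remaining types are the negative constants and the polynomials of degree one. Affine maps reduce them to the following two cases, in which $m$ is defined on the upper half-plane:
\[
\begin{array}{llll}
\text{bulk:}&p=-\pi^2,&m(z)=i\pi,&\sigma(\dd u)=\dd u;\\[2pt]
\text{edge:}&p=z,&m(z)=\sqrt z,&\sigma(\dd u)=\pi^{-1}\sqrt{|u|}\,\mathbf 1_{u<0}\,\dd u.
\end{array}
\]
Let $D$ be the right-continuous primitive of $\g-\sigma$ with $D(0)=0$.

\begin{lemma}[Discrepancy estimate]\label{lem:discr}
Under a Gibbs measure of bulk or edge type, almost surely $D(x)=O(|x|^{1/3})$ as $|x|\to\infty$, and
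\begin{equation}\label{rep}
s(z)=m(z)+\int_\R\frac{D(u)}{(u-z)^2}\,\dd u,\qquad\Im z>0.
\end{equation}
In the edge case $\g(\R_+)<\infty$. In each case $s$ is the function of $\g$ given by the corresponding formula in \eqref{fields}.
\end{lemma}

\subsection{Auxiliary proofs}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Condition on $\FF_\La$. Almost surely there is no particle at $\pm R$, so $s_{\La^c}$ is holomorphic near $[-R,R]$. For smooth $\psi$ set
\begin{equation}\label{A}
A_\psi=\sum_{j\le N}\psi'(x_j)+\beta\sum_{j<k\le N}\frac{\psi(x_j)-\psi(x_k)}{x_j-x_k}-\beta\sum_{j\le N}\psi(x_j)s_{\La^c}(x_j).
\end{equation}
Then $\sum_j\partial_j(\psi(x_j)F\varrho)=(\nabla_{\psi\mathbf 1_\La}F+A_\psi F)\varrho$. Since $\beta>0$, the density $\varrho$ is absolutely continuous in each variable. Integration gives
\begin{equation}\label{ibp}
\E\big[\nabla_{\psi\mathbf 1_\La}F+A_\psi F\,\big|\,\FF_\La\big]=\alpha_+\psi(R)-\alpha_-\psi(-R),
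\end{equation}
where $\alpha_\pm$ are finite and do not depend on $\psi$. Expanding $s=s_{\La^c}+\sum_j(x_j-z)^{-1}$ gives the identity
\begin{equation}\label{alg}
\frac\beta2Y(z)+A_{r_z}=\frac\beta2\big(s_{\La^c}(z)^2+\kappa s_{\La^c}'(z)\big)+\beta\sum_{j\le N}\frac{s_{\La^c}(z)-s_{\La^c}(x_j)}{x_j-z}.
\end{equation}
The right side is holomorphic in the disc $|z|<R$ and locally bounded there, uniformly in the $x_j$. So is $\nabla_{r_z\mathbf 1_{\La^c}}F$. By \eqref{ibp} with $\psi=r_z$, the function
\[
\varphi(z)=\E\Big[Y(z)F-\frac2\beta\nabla_zF\,\Big|\,\FF_\La\Big]
\]
therefore extends holomorphically to this disc.

On the other hand, \eqref{basic} gives $|\varphi(z)|\le C_F(1+|z|^2)^2/|\Im z|^2$ with a deterministic constant. On the circle $|z|=r$ we have $|z^2-r^2|=2r|\Im z|$. Applying the maximum principle to $(z^2-r^2)^2\varphi(z)$, with $1\le r<R$, we get $|\varphi(z)|\le C_F'r^2$ for $|z|\le r/2$. We may now take expectations. Since $r$ and $R$ are arbitrary, $\Phi_F$ is entire with at most quadratic growth.
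\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:discr}]
Consider $z$ with $y=\Im z>0$, and assume $\Re z\le0$ and $|z|\ge1$ in the edge case. Then $|s+m|\ge\Im m\ge|m|/\sqrt2$ and $|m|\ge1$. So \eqref{local1} gives
\begin{equation}\label{sm}
\|s(z)-m(z)\|_{2q}\le C_q(y^{-1}+y^{-2}).
\end{equation}
Let $|x|\ge1$, with $x<0$ in the edge case. Almost surely neither $0$ nor $x$ is a particle. By the argument principle,
\[
\pi D(x)=\Im\int_\Gamma(s-m)\,\dd z,
\]
where $\Gamma$ is the polygonal path through $0$, $i|x|$, $x+i|x|$ and $x$. To control the two feet of $\Gamma$, we use
\begin{equation}\label{foot}
\int_0^\eta|\Re s(x+iy)|\,\dd y\le3\eta\,|s(x+i\eta)|.
\end{equation}
Indeed, a particle at distance $d$ from $x$ contributes at most $d\eta^2/((d^2+y^2)(d^2+\eta^2))$ to $|\Re s(x+iy)-\Re s(x+i\eta)|$. The integral of this over $y$ is at most $\frac\pi2\eta^2/(d^2+\eta^2)$, and these bounds sum to at most $\frac\pi2\eta\Im s(x+i\eta)$.

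Apply \eqref{foot} with $\eta=1$ at $0$ and with $\eta=|x|^{-1/4}$ at $x$. Use \eqref{sm} at the tops of the two feet and on the rest of $\Gamma$. Since $|m|\le C|x|^{1/2}$ on $\Gamma$, this yields $\|D(x)\|_{2q}\le C_q|x|^{1/4}$ for every $q$. By Borel--Cantelli, $D(x)=O(|x|^{1/3})$ along $|x|=k^{2/3}$, $k\in\mathbb N$. The $\sigma$-mass between consecutive such points is bounded, so monotonicity of the counting function fills in the other values.

It remains to treat the positive axis in the edge case. Let $z=x+i$ with $x\ge1$. By \eqref{elem} with $\ell=\sqrt z$, we have $\Im s\le(1+|Q|)/\sqrt x$. Also $|s|\le C\sqrt x+|Q|^{1/2}$. Thus $|s|\Im s\le C(1+|Q|^{3/2})$, and \eqref{local2} gives $\|Q\|_4^2\le C(1+\|Q\|_4^{3/2})$. This norm is finite by \eqref{local1}, so it is bounded uniformly in $x$. Hence $\E[(\Im s(x+i))^4]\le Cx^{-2}$. A particle in $[x,x+1]$ forces $\Im s(x+i)\ge1/2$, so $\g(\R_+)<\infty$ by Borel--Cantelli.

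Since $c=0$ and $m'(z)=\int(u-z)^{-2}\sigma(\dd u)$, the two sides of \eqref{rep} have the same derivative. Their difference tends to zero along $z_n$, by \eqref{sm} and the bound on $D$. This proves \eqref{rep}. Finally, $\int_{-L}^L(u-z)^{-1}\sigma(\dd u)$ equals $i\pi+o(1)$ in the bulk and $\sqrt z-2\sqrt L/\pi+o(1)$ at the edge. Integrating \eqref{rep} by parts gives \eqref{fields}.
\end{proof}

\section{Uniqueness and classification}\label{sec:unique}

\subsection{Uniqueness in the bulk}

\begin{proposition}\label{prop:bulk}
There is at most one Gibbs measure of type $-\pi^2$.
\end{proposition}

\subsubsection{Step 1: Stationarity}

Let $P$ be of type $-\pi^2$. By \eqref{local1}, $s(i)$ has moments of all orders. Removing a cutoff, we see that \eqref{loop} holds for polynomials in the variables $s(w)$ and $s'(w)$. Set $X_n=z_n(Y(z_n)+\pi^2)$. For $0\le k\le n$, the Cauchy--Schwarz inequality gives
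\[
|\nabla_{z_k}Y(\bar z_n)|\le C(1+|s(z_n)|)\int\frac{\g(\dd u)}{|u-z_k||u-z_n|^2}\le C(1+|s(z_n)|)\,2^{-n}\sqrt{\tau_k\tau_n}.
\]
The variables $s(z_n)$ and $2^n\tau_n$ are bounded in every $L^q$, by \eqref{sm}. So \eqref{loop} with $z=z_k$ and $F=\bar X_n$ gives $|\E X_k\bar X_n|\le C2^{-(n-k)/2}$. The Ces\`aro means of $X_n$ therefore tend to zero in $L^2$.

The functions $z_nr_{z_n}$ have modulus at most one and converge pointwise to $-1$. Write $\mathbf 1$ for the constant vector field. For every test function $F$,
\[
\E[X_nF]=\frac2\beta\E[z_n\nabla_{z_n}F]\longrightarrow-\frac2\beta\E[\nabla_{\mathbf 1}F].
\]
Consequently $\E[\nabla_{\mathbf 1}F]=0$. As $c=0$, the operator $\nabla_{\mathbf 1}$ generates the translations $s\mapsto s(\cdot-e)$. These preserve the class of test functions, so $P$ is stationary. Its intensity is one, by Lemma~\ref{lem:discr} and the ergodic theorem.

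\subsubsection{Step 2: Comparison with a reference gas}

Let $P^0$ be the Palm measure of $P$, viewed as a law on increasing sequences $(x_k)_{k\in\mathbb Z}$ with $x_0=0$. We recall three standard facts \cite[Chapter 13]{DVJ}. The measure $P^0$ determines the law of $\g$. Its gaps form a stationary sequence. Under $P$, the configuration seen from its first point in $\R_+$ has law $|x_{-1}|\,P^0$.

By the last fact and Lemma~\ref{lem:discr}, the events
\[
E_K=\{|x_k-k|\le K|k|^{1/3}\text{ for all }k\}
\]
satisfy $P^0(E_K)\to1$ as $K\to\infty$.

Let $\xi=(x_k)_{k\notin[1,n-1]}$. Given $\xi$, the points $x_1<\dots<x_{n-1}$ form the log-gas \eqref{rho} in $(0,x_n)$, with $\omega=e^{-\beta V}$ and
\[
V'(x)=\lim_{L\to\infty}\sum_{k\notin[1,n-1],\ |x_k|\le L}\frac1{x_k-x}.
\]
To see this under $P$, label the particles from the first one in $\R_+$ and condition $G_\La$ further on all particles but these $n-1$. Then let $R\to\infty$. The statement passes to $P^0$ because $|x_{-1}|$ is a function of $\xi$, and because the limit above commutes with translations by Lemma~\ref{lem:discr}.

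Rescale by $t_k=nx_k/x_n$. Given $\xi$, the law $\mu_\xi$ of $t=(t_1,\dots,t_{n-1})$ has density proportional to $\exp(-\beta[H(t)+\sum_kv_\xi(t_k)])$ on $\{0<t_1<\dots<t_{n-1}<n\}$, where
\[
H(t)=-\sum_{1\le j<k\le n-1}\log(t_k-t_j),\qquad v_\xi(u)=V(x_nu/n).
\]
Let $v$ be a primitive of $\log(u/(n-u))$ on $(0,n)$. It is convex. Put $U(t)=H(t)+\sum_kv(t_k)$, and let $\mu$ be the probability measure proportional to $e^{-\beta U}\dd t$ on the convex set
\[
\mathcal R=\big\{n^{-1}\le t_1<\dots<t_{n-1}\le n-n^{-1},\quad|t_k-k|\le2Kn^{1/3}\text{ for all }k\big\}.
\]
The measure $\mu$ depends on $n$ and $K$, but not on $P$.

\begin{lemma}\label{lem:compare}
For fixed $K$, large $n$ and every Borel set $B\subset\mathcal R$,
\[
P^0(E_K\cap\{t\in B\})\le\exp(C_Kn^{2/3}\log n)\,\mu(B).
\]
\end{lemma}

\begin{proof}
Fix $\xi$ satisfying the bounds that define $E_K$. For $0<x<x_n$, the symmetric integral of $(u-x)^{-1}$ over $\R\setminus(0,x_n)$ equals $\log(x/(x_n-x))$. The discrepancies on $[x_n,u]$ and on $[-u,0]$ are at most $C_K(n^{1/3}+u^{1/3})$. Integration by parts on the two half-lines gives
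\[
\Big|V'(x)-\log\frac x{x_n-x}\Big|\le\frac{C_Kn^{1/3}}{\min(x,x_n-x)}.
\]
Put $d(u)=\min(u,n-u)$ and $W=v_\xi-v$. Since $|x_n/n-1|\le Kn^{-2/3}$ and $|v'|\le n/d$, we obtain $|W'|\le C_Kn^{1/3}/d$.

Let $t\in\mathcal R$. If $d(k)\ge4Kn^{1/3}$, then $|W(t_k)-W(k)|\le C_Kn^{2/3}/d(k)$. For each of the $O(n^{1/3})$ other indices, this difference is at most $C_Kn^{1/3}\log n$. Thus $\sum_kW(t_k)$ oscillates by at most $C_Kn^{2/3}\log n$ on $\mathcal R$. It follows that
\[
\mu_\xi(B)\le\mu_\xi(B\mid\mathcal R)\le\exp(C_Kn^{2/3}\log n)\,\mu(B),
\]
and we integrate over $\xi$.
\end{proof}

\subsubsection{Step 3: Concentration and conclusion}

Let $f\in C_c^\infty((0,\infty)^r)$ be real, let $g_k=t_{k+1}-t_k$, and set
\[
M_n(t)=\frac1n\sum_{k=1}^{n-r-1}f(g_k,\dots,g_{k+r-1}).
\]
For $t,t'\in\mathcal R$ put $a_k=\min(1,|\log(g_k/g_k')|)$. Then $|M_n(t)-M_n(t')|\le C_fn^{-1}\sum_{k=1}^{n-2}a_k$. Every term of $U$ is convex. Keeping only the nearest-neighbor terms and using Cauchy--Schwarz, we get
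\[
\frac{U(t)+U(t')}2-U\Big(\frac{t+t'}2\Big)\ge\sum_{k=1}^{n-2}\log\frac{g_k+g_k'}{2\sqrt{g_kg_k'}}\ge\frac1{10}\sum_{k=1}^{n-2}a_k^2\ge\delta_fn\,|M_n(t)-M_n(t')|^2,
\]
with $\delta_f>0$.

The Pr\'ekopa--Leindler inequality \cite{Pr} states that nonnegative measurable functions with $h(\frac{t+t'}2)^2\ge h_1(t)h_2(t')$ for all $t,t'$ satisfy $(\int h)^2\ge\int h_1\int h_2$. Let $\alpha<\alpha'$. Take for $h$ the density of $\mu$, and for $h_1,h_2$ its restrictions to $\{M_n\le\alpha\}$ and $\{M_n\ge\alpha'\}$, each multiplied by $e^{\beta\delta_fn(\alpha'-\alpha)^2}$. This gives
\begin{equation}\label{conc}
\mu(M_n\le\alpha)\,\mu(M_n\ge\alpha')\le e^{-2\beta\delta_fn(\alpha'-\alpha)^2}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:bulk}]
Let $P$ and $\tilde P$ be of type $-\pi^2$. Suppose that the Palm expectations of $f$, evaluated on $r$ consecutive gaps, satisfy $\E^0f<\alpha<\alpha'<\tilde\E^0f$. The gaps are stationary and $x_n/n\to1$, so $\E^0M_n(t)\to\E^0f$ and $\tilde\E^0M_n(t)\to\tilde\E^0f$. Since $M_n$ is bounded, there is $\varepsilon>0$ such that, for large $n$,
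\[
P^0(M_n\le\alpha)\ge3\varepsilon,\qquad\tilde P^0(M_n\ge\alpha')\ge3\varepsilon.
\]
Choose $K$ so that $E_K$ has probability at least $1-\varepsilon$ under both measures. On $E_K$ we have $|t_k-k|\le2Kn^{1/3}$ for $1\le k<n$. By stationarity of the gaps, $t_1$ and $n-t_{n-1}$ exceed $1/n$ with probability tending to one.

Lemma~\ref{lem:compare} now shows that both factors in \eqref{conc} are at least $\varepsilon\exp(-C_Kn^{2/3}\log n)$. This is impossible for large $n$. Hence $\E^0f=\tilde\E^0f$ for all $f$, and $P^0=\tilde P^0$. The configurations have the same law, and they determine $s$ by Lemma~\ref{lem:discr}.
\end{proof}

\subsection{Uniqueness at the edge}

\begin{proposition}\label{prop:edge}
There is at most one Gibbs measure of type $z$.
\end{proposition}

We use the continuous Holley inequality \cite[Theorem 2.2]{KR}. If two probability densities on $\R^n$ satisfy
\begin{equation}\label{holley}
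f(x\wedge y)\,\hat f(x\vee y)\ge f(x)\,\hat f(y)\qquad\text{for all }x,y,
\end{equation}
then $\int\phi f\le\int\phi\hat f$ for every bounded, coordinatewise increasing $\phi$.

\begin{proof}
Take independent samples $s,\tilde s$ from two such measures, and label their particles in decreasing order. By Lemma~\ref{lem:discr}, $k=\frac2{3\pi}|x_k|^{3/2}+O(|x_k|^{1/3})$. Therefore $x_k+(3\pi k/2)^{2/3}\to0$, and likewise for $\tilde x_k$.

Fix $\varepsilon>0$, and put $\hat s=\tilde s(\cdot-\varepsilon)$ and $\hat x_k=\tilde x_k+\varepsilon$. The events $B_n=\{x_k\le\hat x_k\text{ for all }k>n\}$ have probability tending to one. Moreover,
\begin{equation}\label{diff}
s(z)-\hat s(z)=\sum_k\Big(\frac1{x_k-z}-\frac1{\hat x_k-z}\Big).
\end{equation}
Indeed, the series converges absolutely and both sides have the same derivative. Both tend to zero along $z_n$, the left side by \eqref{rep}.

Given $(x_k)_{k>n}$, the first $n$ particles have a density
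\[
f\propto\mathbf 1_{x_1>\dots>x_n>x_{n+1}}\prod_{j<k\le n}(x_j-x_k)^\beta\prod_{j\le n}e^{-\beta V(x_j)},\qquad V'(u)=s(u)-\sum_{j\le n}\frac1{x_j-u}.
\]
Here $V'$ depends only on $(x_k)_{k>n}$, by \eqref{fields}. This follows by conditioning $G_\La$ further, on the event $\{-R<x_{n+1},\ x_1<R\}$, and letting $R\to\infty$. Define $\hat f$ and $\hat V$ in the same way. On $B_n$, \eqref{diff} gives
\[
(V-\hat V)'(u)=\sum_{k>n}\frac{\hat x_k-x_k}{(x_k-u)(\hat x_k-u)}\ge0\qquad\text{for }u>\hat x_{n+1}.
\]

We check \eqref{holley} on $B_n$, factor by factor. The indicators satisfy it because $x_{n+1}\le\hat x_{n+1}$. The one-body factors satisfy it because $V-\hat V$ is nondecreasing. For a pair $j<k$, the numbers $x_j\wedge y_j-x_k\wedge y_k$ and $x_j\vee y_j-x_k\vee y_k$ lie between $x_j-x_k$ and $y_j-y_k$ and have the same sum, so their product is at least as large.

Let $\phi$ be bounded, continuous and increasing on $\R^r$, and let $n\ge r$. We obtain
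\[
\E[\phi(x_1,\dots,x_r)\mathbf 1_{B_n}]\le\E[\phi(\tilde x_1+\varepsilon,\dots,\tilde x_r+\varepsilon)\mathbf 1_{B_n}].
\]
Let $n\to\infty$, then $\varepsilon\to0$, and exchange the two measures. The configurations have the same law, and they determine the fields.
\end{proof}

\subsection{Proof of Theorems \ref{thm:class} and \ref{thm:DLR}}

\paragraph{From configurations to fields.} Suppose that one of the limits \eqref{weights} exists in $(0,\infty)$ on $\La$. Multiplying its values at $x$ and $-x$ shows that $\prod_{u\in\g_{\La^c}}(1-x^2/u^2)>0$, so $\int(1+u^2)^{-1}\dd\g<\infty$. The terms $\log(1-x/u)+x/u$ are then summable. Hence the corresponding limit in \eqref{fields} exists, and defines $s\in\HH$ with $c=0$ and $e^{-\beta V}\propto\omega$. Conversely, the existence of the limit in \eqref{fields} for such a configuration gives that of the weight. Thus $\g$ solves the bulk or edge DLR equations if and only if the corresponding field \eqref{fields} is defined in $\HH$ and its law is a Gibbs measure.

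\paragraph{The measure $\mathsf S$.} By \cite[Theorem 2.1]{DHLM}, $\Sine$ solves the bulk DLR equations, so $\mathsf S$ is a Gibbs measure. By the discrepancy estimates of \cite[Section 2.4]{DHLM}, $\g([-L,L])/2L\to1$ in probability. According to Lemmas~\ref{lem:finite} and~\ref{lem:discr}, this ratio tends to $\rho$ under type $-\pi^2\rho^2$, and to $0$ or $\infty$ under all other types. So $\mathsf S$ has type $-\pi^2$.

\paragraph{The measure $\mathsf A$.} Each $\mathsf H_{N,c,h}$ is a Gibbs measure. Expanding $Y$ at infinity shows that its type is $(cz+h)^2-2cN+\kappa c$. Take $c=N^{-1/3}/2$ and $h=N^{1/3}$. The particles are then distributed as $N^{1/6}(\lambda_j-2\sqrt N)$ under \eqref{GbE}, and the type is $c^2z^2+z+\kappa c$, which tends to $z$. By \eqref{local1} at $z=i$, these laws are tight in $\HH$. Let $P$ be a limit point. Its configuration is $\Airy$, by \cite{RRV}.

For all but countably many $R$, $P$-almost surely there is no particle at $\pm R$. Suppose $s_k\to s$ with $s$ of this kind. The numbers of particles in $\La$ are eventually equal, and $(s_k)_{\La^c}\to s_{\La^c}$ uniformly near $[-R,R]$. So $G_\La\phi$ is $P$-almost everywhere continuous for bounded continuous $\phi$, and $P$ is a Gibbs measure. The bound \eqref{local1} passes to the limit, so $P$ has type $z$. By Lemma~\ref{lem:discr}, the second limit in \eqref{fields} exists and $P=\mathsf A$.

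\begin{proof}[Proof of Theorem~\ref{thm:class}]
Condition a Gibbs measure on $p_s$, and also on $(N,c,h)$ when the configuration is finite. By Lemma~\ref{lem:finite}, Propositions~\ref{prop:bulk} and~\ref{prop:edge}, and affine covariance, almost every conditional law belongs to the stated list. Each measure in the list is the only Gibbs measure on which these invariant variables take its particular values. This gives extremality and the uniqueness of the mixture.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DLR}]
Pass to the field and apply Theorem~\ref{thm:class}. Since $c=0$, the only possible finite component is the empty configuration. It remains to see for which components each limit in \eqref{fields} exists and equals $s$.

For the dilations of $\mathsf S$, and for the empty configuration with $h=0$, the first limit equals $s$ and the second diverges. For the image of $\mathsf A$ under $u\mapsto e+\lambda u$, Lemma~\ref{lem:discr} gives
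\[
\sum_{u\in\g,\,|u|\le L}\frac1{u-z}=s(z)-\operatorname{sign}(\lambda)\,|\lambda|^{-3/2}\,\frac{2\sqrt L}\pi+o(1).
\]
So the first limit diverges. The second exists exactly when $\lambda=1$, and it then equals $s$. This proves both descriptions.

Finally, a tail event of $\g$ is invariant. Conditioning $\mathsf A$ on a tail event of positive probability gives a Gibbs measure of type $z$, which must be $\mathsf A$. The event therefore has probability one.
\end{proof}

\section{From loop equations to DLR equations}\label{sec:converse}

Let $P$ satisfy the assumptions of Theorem~\ref{thm:loop}. By Proposition~\ref{prop:local} and the remark following it, $p_s=p$ almost surely. In view of Section~\ref{sec:unique}, it suffices to prove that $P$ is a Gibbs measure. Multiple points are not excluded at this stage, and difference quotients are extended by continuity. Step 2 is related to the passage to the BBGKY hierarchy in \cite{BH}.

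\paragraph{Step 1: More observables.} By \eqref{local1}, $\|s(i)\|_q\le C\sqrt q$, so $|s(i)|$ has all exponential moments. Let $\ell$ be a real linear combination of variables $\Re s(w)$ and $\Im s(w)$. Then $|\ell|+|\nabla_z\ell|\le C|s(i)|$. Summing the exponential series extends \eqref{loop} from polynomials to $F=e^{i\ell}$.

For real $f\in C_c^\infty(\R)$, let $f^\eta$ be its Poisson extension at height $\eta\le1$. We have
\[
\frac1\pi\int f(t)\Im s(t+i\eta)\,\dd t=\int f^\eta\,\dd\g+\frac{c\eta}\pi\int f.
\]
The functions $f^\eta$ and $(f^\eta)'$ are bounded by $C/(1+u^2)$, and converge to $f$ and $f'$. Use Riemann sums in $t$, then let $\eta\to0$. By dominated convergence, we may also include the variables $\int f\,\dd\g$ in $\ell$, with $\nabla_\psi\int f\,\dd\g=\int\psi f'\,\dd\g$. Fourier inversion then gives \eqref{loop} for
\begin{equation}\label{class}
F=\phi(\ell_1,\dots,\ell_k),\qquad\phi\in C_c^\infty(\R^k),
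\end{equation}
where the $\ell_j$ are any such combinations.

\paragraph{Step 2: Boundary values.} Let $\psi\in C_c^\infty(\La)$ be real. Apply to \eqref{loop} the operation
\[
J_\eta:\ \varphi\longmapsto\frac1{2\pi i}\int\psi(t)\big(\varphi(t+i\eta)-\varphi(t-i\eta)\big)\dd t.
\]
It sends $z\mapsto r_z(u)$ to $\psi^\eta(u)$, and $J_\eta\varphi\to0$ when $\varphi$ is holomorphic across $\La$. The identity \eqref{alg} holds for every $s\in\HH$, so $\frac\beta2J_\eta Y\to-A_\psi$ pointwise on $\HH$.

Near the support of $\psi$ we have $|Y(z)|\le C(1+|s(i)|^2)/|\Im z|^2$. So in each half-plane $Y$ has a third primitive bounded by $C(1+|s(i)|^2)$ there. Three integrations by parts bound $J_\eta Y$ by a multiple of this integrable quantity. We conclude that, for $F$ as in \eqref{class},
\begin{equation}\label{stein}
\E[\nabla_\psi F+A_\psi F]=0.
\end{equation}

\paragraph{Step 3: Conditioning.} Choose $\chi_k\in C_c^\infty(\La)$ equal to one near the support of $\psi$ and increasing to $\mathbf 1_\La$. The variables $\int\chi_k\,\dd\g$ and $s(w)-\int\chi_kr_w\,\dd\g$ are annihilated by $\nabla_\psi$. They converge to $N$ and $s_{\La^c}(w)$. Multiply $F$ by a smooth compactly supported function of finitely many of them, and let $k\to\infty$. This shows that \eqref{stein} holds conditionally on $\FF_\La$.

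Let $\nu$ be the conditional law of the interior points, symmetrized on $\La^N$. For a smooth vector field $X$ on $\La^N$ that is equivariant under permutations, set
\[
\mathcal LX=\operatorname{div}X+\beta\sum_{j<k}\frac{X_j-X_k}{x_j-x_k}-\beta\sum_jX_jV'(x_j).
\]
If $X_j=F(x)\psi(x_j)$ with $F$ symmetric, then $\mathcal LX=\nabla_\psi F+A_\psi F$. We claim that, almost surely,
\begin{equation}\label{div}
\int\mathcal LX\,\dd\nu=0\qquad\text{for all equivariant }X\in C_c^\infty(\La^N;\R^N).
\end{equation}

First let $X=\prod_l\chi(x_l)\,\Pi$, with $\chi\in C_c^\infty(\La)$ and $\Pi$ polynomial and equivariant. Each $\Pi_j$ is the same polynomial in $x_j$ and the power sums, and $\prod_l\chi(x_l)$ is a polynomial in the variables $\int\chi^r\dd\g$. The powers may be cut off outside the support of $\chi$. So $X$ is a finite sum of fields $F(x)\psi(x_j)$ covered by \eqref{stein}. A countable family of such $X$ approximates every field in \eqref{div} in $C^1$, with supports in a fixed compact set. Since $X_j-X_k$ vanishes when $x_j=x_k$, the functions $\mathcal LX$ then converge uniformly. This proves the claim.

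\paragraph{Step 4: Identification of $\nu$.} Away from the diagonals, $\mathcal LX=\varrho^{-1}\operatorname{div}(\varrho X)$. Every compactly supported field in the chamber $\{x_1<\dots<x_N\}$ has an equivariant extension. So \eqref{div} says that the distribution $\varrho^{-1}\nu$ has zero gradient in this connected open set. Hence $\nu$ is a multiple of $\varrho\,\dd x$ off the diagonals.

To exclude multiple points, take $\chi\ge0$ in $C_c^\infty(\La)$ and an odd function $\theta\in C_c^\infty(\R)$ with $\theta'(0)=1$. Apply \eqref{div} to
\[
X_j=\prod_l\chi(x_l)\sum_k\delta\,\theta\Big(\frac{x_j-x_k}\delta\Big).
\]
These fields are bounded in $C^1$ as $\delta\to0$, so $\mathcal LX$ is bounded. If the distinct coordinates of $x$ have multiplicities $n_1,n_2,\dots$, then for small $\delta$,
\[
\mathcal LX(x)=\prod_l\chi(x_l)\sum_an_a(n_a-1)\Big(1+\frac{\beta n_a}2\Big).
\]
By dominated convergence, this nonnegative function has zero $\nu$-integral. As $\chi$ is arbitrary, $\nu$ does not charge the diagonals.

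Thus $\nu=\varrho\,\dd x$, and $P$ is a Gibbs measure of type $p$. Propositions~\ref{prop:bulk} and~\ref{prop:edge} identify it, after a dilation when $p=-1$. This proves Theorem~\ref{thm:loop}. \qed

\end{document}
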